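\documentclass[oneside]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{A systolic inequality for the Willmore energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every closed embedded surface in $\R^3$ of genus $p\geq1$, area $\A$, and Willmore energy $\W$ carries a nonseparating closed geodesic of length at most $C\W^{7/2}\sqrt{\A}/p$. For bounded energy, this improves Gromov's rate $\log p/\sqrt p$ to the optimal rate $1/p$, and almost half of the homology is generated at this scale. The result fails for immersed surfaces and for embedded surfaces in $\R^5$. The proof rests on an estimate for the Gauss map which is independent of the genus.
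\end{abstract}
\maketitle

\section{Introduction}
Let $\Sigma$ be a closed, connected, oriented Riemannian surface of genus $p$ and area $\A$, and let $\ell(\Sigma)$ be the length of its shortest closed geodesic. For $L>0$, let $V(L)\subset H_1(\Sigma;\Z_2)$ be the span of the closed curves of length at most $L$, and put
\[
 \ell_k(\Sigma):=\min\{L>0\mid \dim V(L)\geq k\},\qquad 1\leq k\leq 2p.
\]
These numbers are the lengths of homologically independent embedded closed geodesics, see Lemma~\ref{lem:basis}. In particular $\ell\leq\ell_1$. A surface with many handles must have a short one: Gromov \cite{Gromov83,Gromov96} proved that
\begin{equation}\label{eq:gromov}
 \ell_1(\Sigma)\leq C\,\frac{\log(p+1)}{\sqrt p}\,\sqrt{\A}.
\end{equation}
The hyperbolic surfaces of Buser--Sarnak \cite{BS} show that this rate is optimal. Balacheff--Parlier--Sabourau \cite{BPS} extended \eqref{eq:gromov} to $\ell_k$ for $k\leq\lambda p$, with a constant depending on $\lambda<1$.

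Suppose now that $\Sigma$ lies in Euclidean space, with area measure $\mu$, second fundamental form $A$, and mean curvature vector $H=\tr A$. Its Willmore energy is
\[
 \W:=\frac14\int_\Sigma|H|^2\dd\mu\geq4\pi .
\]
M\"uller--Rupp--Scharrer \cite{MRS} showed that this energy governs the length of closed geodesics on spheres: if $p=0$ and $\W<6\pi$, then $\ell\geq c\,(6\pi-\W)\sqrt\A$. They also showed that in every positive genus, $\ell/\sqrt\A$ can be arbitrarily small at almost minimal energy. This leaves open what the Willmore energy does say about closed geodesics in higher genus. It does not bound the genus, since there are embedded surfaces of every genus with $\W<8\pi$, see \cite{Lawson,Kusner}.

We show that, for embedded surfaces in $\R^3$, the energy forces closed geodesics to be far shorter than \eqref{eq:gromov} predicts, and we determine the rate.

\subsection{Main results}
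\begin{theorem}\label{thm:systole}
There is a universal constant $C$ such that every closed, connected, smoothly embedded surface $\Sigma\subset\R^3$ of genus $p\geq1$ satisfies
\[
 \ell(\Sigma)\leq\ell_{\lceil p/2\rceil}(\Sigma)\leq C\,\W^{7/2}\,\frac{\sqrt\A}{p}.
\]
\end{theorem}

If we do not track the dependence on the energy, we can count short geodesics at every scale.

\begin{theorem}\label{thm:count}
For every $\Lambda$ there is a constant $C(\Lambda)$ with the following property. If $\Sigma$ is as in Theorem~\ref{thm:systole} and $\W\leq\Lambda$, then for every $L>0$ there are at least
\[
 p-C(\Lambda)\frac{\sqrt\A}{L}
\]
homologically independent embedded closed geodesics of length at most $L$ on $\Sigma$. Consequently, after enlarging the constant,
\[
 \ell_{p+1-k}(\Sigma)\leq C(\Lambda)\frac{\sqrt\A}{k}\quad\text{for }1\leq k\leq p,
 \qquad
 \sum_{k=1}^p\ell_k(\Sigma)\leq C(\Lambda)\log(p+1)\sqrt\A .
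\]
\end{theorem}

No smallness of the energy is assumed. The theorems apply with universal constants to the Willmore minimizers of all genera and to all their M\"obius images, as these are embedded with $\W<8\pi$, see \cite{Simon,Kusner,BK}. By conformal invariance, they also apply to minimal surfaces in the round sphere.

\begin{cor}\label{cor:minimal}
Let $\Sigma\subset\mathbb S^3$ be a closed embedded minimal surface of genus $p\geq1$ and area at most $\Lambda$. Then $\dim V(L)\geq p-C(\Lambda)/L$ for all $L>0$. In particular,
\[
 \ell_1(\Sigma)\leq \frac{C(\Lambda)}{p}\qquad\text{and}\qquad 1+\max_\Sigma|A|\geq c(\Lambda)\,p .
\]
\end{cor}

The Gauss--Bonnet theorem only gives curvature of order $\sqrt p$ here. Matthiesen--Siffert \cite{MS} proved, without an area bound and without a rate, that the systole of embedded minimal surfaces in a three-manifold of positive Ricci curvature tends to zero as the genus grows. For bounded area, Song \cite{Song} estimated the genus in terms of the Morse index. Sharp upper bounds for $\ell$ by the total mean curvature are known for convex hypersurfaces \cite{AP,DH}. We know of no earlier improvement of the power of $p$ in \eqref{eq:gromov} under a bound on the Willmore energy.

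The analytic input is an estimate for the oscillation of the unit normal $\nu$. Since
\begin{equation}\label{eq:GB}
 \int_\Sigma|A|^2\dd\mu=4\W+8\pi(p-1),
\end{equation}
the energy does not control one derivative of $\nu$ in $L^2$. It does control half a derivative of the tangent plane, in the sense of part (i) below. We call a ball $B$ of radius $s$ \emph{$\varepsilon$-tilted} if
\[
 \int_B\int_B|\nu(x)\times\nu(y)|^2\dd\mu(x)\dd\mu(y)\geq\varepsilon s^4 .
\]

\begin{theorem}\label{thm:tilt}
Let $\Sigma$ be a closed immersed surface in $\R^3$ and let $r>0$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item With a universal constant $C$, and with distances measured in $\R^3$,
\[
 \frac1{r^3}\iint_{|x-y|<r}|\nu(x)\times\nu(y)|^2\dd\mu(x)\dd\mu(y)\leq C\,\W^{3/2}\sqrt\A .
\]
\item If $\W\leq\Lambda$ and $\varepsilon>0$, then the union of all $\varepsilon$-tilted balls of radius at most $r$ can be covered by countably many balls whose radii satisfy
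\[
 \rho_i\leq C(\Lambda,\varepsilon)\,r,\qquad \sum_i\rho_i\leq C(\Lambda,\varepsilon)\sqrt\A .
\]
\end{enumerate}
\end{theorem}

The estimates of Naber--Valtorta \cite{NV} for the quantitative strata of a varifold concern points at which no scale is flat. Part (ii) concerns points at which some scale is not flat, and so it also sees small catenoidal necks.

The idea behind Theorems~\ref{thm:systole} and~\ref{thm:count} is as follows. A triangulation of $\R^3$ of mesh $r$ cuts $\Sigma$ into small tiles. Replace the tiles by disks, one for each boundary curve. Every handle which disappears accounts for a curve of length comparable to $r$, so it suffices to bound the genus of the new surface. About $\A/r^2$ tetrahedra meet $\Sigma$, and counting them gives the rate $p^{-1/2}$. We show that a tetrahedron in which the sheets of $\Sigma$ are almost parallel contributes only the square of their tilt. This is where embeddedness enters, as it prevents the sheets from forming a branched cover. By Theorem~\ref{thm:tilt}, the contributions add up to a multiple of $\sqrt\A/r$.

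\subsection{Optimality discussion}
The following examples use familiar gluing constructions. The details are given in Section~\ref{sec:examples}.

\begin{example}[Optimality of the rate]\label{ex:rate}
For every large $p$ there is an embedded surface in $\R^3$ of genus $p$ with $\W<9\pi$ and $\ell\geq c\sqrt\A/p$. There are also embedded surfaces with arbitrarily large $\W$ and $\ell\geq c\,\W^{3/2}\sqrt\A/p$.
\end{example}

Although the homology has dimension $2p$, the number $p$ in Theorem~\ref{thm:count} cannot be increased.

\begin{example}[Optimality of the number of geodesics]\label{ex:number}
For every $p\geq1$ there is an embedded surface in $\R^3$ of genus $p$ with $\W<9\pi$ and $\ell_{p+1}\geq c\sqrt{\A/p}$.
\end{example}

\begin{example}[Necessity of the embedding in $\R^3$]\label{ex:immersed}
For every $p\geq1$ there is an immersed surface in $\R^3$ of genus $p$ with $\W<13\pi$ and $\ell_1\geq c\sqrt{\A/p}$. There is also an embedded surface in $\R^5$ with these properties.
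\end{example}

Two problems remain unsolved.

\begin{question}
Does Theorem~\ref{thm:systole} hold with the exponent $3/2$ in place of $7/2$? Can the logarithm in Theorem~\ref{thm:count} be removed?
\end{question}

\section{Preliminaries}
The letters $c$ and $C$ denote positive constants, which are universal unless stated otherwise. We write $B_r(z)$ for open balls in $\R^3$ and $D_r(x)$ for open intrinsic balls in $\Sigma$. Homology has coefficients in $\Z_2$.

\subsection{Area bounds and consequences}
For a closed immersed surface, Simon's monotonicity formula \cite[Section~1]{Simon} gives
\begin{equation}\label{eq:upper}
 \mu(B_r(z))\leq C\W r^2\qquad\text{for all }z\in\R^3,\ r>0 .
\end{equation}
If the surface is connected, its extrinsic diameter is at most $C\sqrt{\W\A}$, see \cite[Lemma~1.1]{Simon}. The next lemma is standard, compare \cite{Topping}.

\begin{lemma}\label{lem:area}
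Let $\Sigma\subset\R^3$ be a closed connected surface and $r>0$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For all $x\in\Sigma$ we have $r^{-2}\mu(D_r(x))+\int_{D_r(x)}|H|^2\dd\mu\geq c_0$, with a universal $c_0>0$.
\item The class of every closed curve in $\Sigma\cap B_r(z)$ belongs to $V(C\W r)$.
\item We have $V(C\W^{3/2}\sqrt\A)=H_1(\Sigma)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $a(s):=\mu(D_s(x))$. Apply the Michael--Simon inequality $\|f\|_{L^2}\leq C\int(|\nabla f|+|H||f|)\dd\mu$ of \cite{MichaelSimon} to approximations of the characteristic function of $D_s(x)$. For almost every $s<r$ this gives
\[
 \sqrt{a(s)}\leq Ca'(s)+C\|H\|_{L^2(D_r(x))}\sqrt{a(s)} .
\]
If $C\|H\|_{L^2(D_r(x))}\leq1/2$, then $(\sqrt a)'\geq c$, and (i) follows.

For (ii), let $x_0$ be a point of the curve and let $d$ be the maximal intrinsic distance from $x_0$ along it. The curve contains points $x_i$ at distance $2ir$ from $x_0$ for all integers $0\leq i\leq d/2r$. The balls $D_r(x_i)$ are disjoint and lie in $B_{2r}(z)$. Summing (i) and using \eqref{eq:upper}, we obtain $d\leq C\W r$. Divide the curve into arcs of length at most $r$ and join their endpoints to $x_0$ by shortest paths. This writes its class as a sum of classes of curves of length at most $2d+r$.

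Part (iii) follows from (ii) and the diameter bound.
\end{proof}

\subsection{Short homology bases}
\begin{lemma}\label{lem:basis}
On a closed oriented Riemannian surface of genus $p$, the space $H_1(\Sigma)$ has a basis of embedded closed geodesics of lengths $\ell_1,\dots,\ell_{2p}$.
\end{lemma}
\begin{proof}
Choose inductively a shortest closed curve $\gamma_k$ whose class is not in the span of $\gamma_1,\dots,\gamma_{k-1}$. It is a closed geodesic of length $\ell_k$. A self-intersection would split it into two shorter closed curves. Both would belong to that span, and then so would $\gamma_k$.
\end{proof}

\section{The Newtonian potential and the Gauss map}\label{sec:potential}
In this section we prove Theorem~\ref{thm:tilt}. The surface is only assumed to be immersed, and we regard $\mu$, $h:=H\mu$, and $N:=(\nu\otimes\nu)\mu$ as measures on $\R^3$. The first variation formula reads $\Div(\mu I-N)=h$.

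Fix a radially nonincreasing $\psi\in C_c^\infty(\R^3)$ with $\int\psi=1$ and $\{\psi>0\}=B_1(0)$. A subscript $s$ denotes convolution with $\psi_s:=s^{-3}\psi(\cdot/s)$. Let $u$ be the solution of $\Delta u=\mu$ which decays at infinity, and set
\[
 X:=\nabla u,\qquad G:=D^2u-N .
\]
Then, as distributions,
\begin{equation}\label{eq:G}
 \tr G=0,\qquad \Div G=h .
\end{equation}
For a symmetric matrix $M$, put $q(M):=(\tr M)^2-|M|^2$. The quantity we wish to estimate is
\begin{equation}\label{eq:qN}
 q(N_s)(z)=\iint\psi_s(z-x)\psi_s(z-y)|\nu(x)\times\nu(y)|^2\dd\mu(x)\dd\mu(y)\geq0 .
\end{equation}
The key observation is that the nonnegative function
\[
 \E_s:=q(N_s)+|G_s|^2
\]
is a divergence, up to a term containing the mean curvature. This can be viewed as a mollified form of Reilly's formula \cite{Reilly}, applied on both sides of the surface. The use of that formula for embedded minimal surfaces goes back to Choi--Wang \cite{CW}. For other gains of integrability for positive tensors with controlled divergence, see Serre \cite{Serre}.

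\begin{lemma}\label{lem:identities}
We have
\begin{align}
 \E_s&=q(D^2u_s)+2\Div(G_sX_s)-2\langle X_s,h_s\rangle,\label{eq:I}\\
 q(D^2u_s)&=\Div\Div\bigl(X_s\otimes X_s-|X_s|^2I\bigr),\label{eq:null}\\
 |X_s|^2\mu_s&\leq\Div\bigl(|X_s|^2X_s\bigr)+2|G_s||X_s|^2,\label{eq:II}\\
 |h_s|^2&\leq\mu_s\,(|H|^2\mu)_s.\label{eq:CS}
\end{align}
These relations remain true if an affine function is subtracted from $u$.
\end{lemma}
\begin{proof}
By \eqref{eq:G},
\[
 q(N_s)=q(D^2u_s)+2\langle D^2u_s,G_s\rangle-|G_s|^2,\qquad
 \langle D^2u_s,G_s\rangle=\Div(G_sX_s)-\langle X_s,h_s\rangle .
\]
This proves \eqref{eq:I}. Both sides of \eqref{eq:null} equal $\Div(\Delta u_s\,X_s-D^2u_s\,X_s)$. Next,
\[
 \Div(|X_s|^2X_s)=|X_s|^2\mu_s+2\langle N_sX_s,X_s\rangle+2\langle G_sX_s,X_s\rangle,
\]
and $N_s\geq0$ gives \eqref{eq:II}. Finally, \eqref{eq:CS} is the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{lem:L4}
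Let $\lambda$ be a measure on $\R^3$ of mass at most $M$ with $\lambda(B_\rho(z))\leq D\rho^2$ for all balls. Then the gradient $Y$ of its Newtonian potential satisfies $\|Y\|_{L^4(\R^3)}\leq CM^{3/8}D^{5/8}$.
\end{lemma}
\begin{proof}
We have $|Y(z)|\leq C\sum_\rho\rho^{-2}\lambda(B_\rho(z))$, where $\rho$ runs through the integer powers of $2$. Since $\int\lambda(B_\rho(z))\dd z\leq CM\rho^3$,
\[
 \|Y\|_{L^4}\leq C\sum_\rho\rho^{-5/4}M^{1/4}\min\{D\rho^2,M\}^{3/4}.
\]
The terms decay geometrically on both sides of $\rho=\sqrt{M/D}$, which gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tilt}(i)]
At infinity, $X_s=O(|z|^{-2})$ and $G_s=D^2u_s=O(|z|^{-3})$. Thus $J:=\int\E_s\dd z$ is finite and the divergences in Lemma~\ref{lem:identities} integrate to zero. We obtain
\[
 J=-2\int\langle X_s,h_s\rangle\dd z\leq4\sqrt\W\Bigl(\int|X_s|^2\mu_s\dd z\Bigr)^{1/2},
 \qquad
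 \int|X_s|^2\mu_s\dd z\leq2\sqrt J\,\|X\|_{L^4}^2 .
\]
Hence $J^{3/4}\leq C\sqrt\W\,\|X\|_{L^4}\leq C\W^{9/8}\A^{3/8}$ by \eqref{eq:upper} and Lemma~\ref{lem:L4}. That is,
\begin{equation}\label{eq:energy}
 \int_{\R^3}\E_s\dd z\leq C\,\W^{3/2}\sqrt\A\qquad\text{for all }s>0 .
\end{equation}
Take $s=r$, integrate \eqref{eq:qN}, and use that $\psi_r*\psi_r\geq cr^{-3}$ on $B_r(0)$.
\end{proof}

For part (ii) we need one measure which detects tilted balls of all sizes. Let $\omega$ be a weak limit of the measures $\E_s\dd z$ along some sequence $s\to0$. By \eqref{eq:energy}, $\omega(\R^3)\leq C\W^{3/2}\sqrt\A$. Under dilations, $\omega$ scales like a length.

\begin{lemma}\label{lem:convex}
Let $v\colon\R^3\to\R$ be convex, with $\Div\Div(\nabla v\otimes\nabla v-|\nabla v|^2I)=0$ as a distribution. Then $\{d\in\R^3\mid D^2v\,d=0\}$ has dimension at least two.
\end{lemma}
\begin{proof}
It suffices to show that this subspace meets each two-dimensional subspace nontrivially. We may take the latter to be $\{z_3=0\}$. By the identity \eqref{eq:null} for $v_s$, we have $q(D^2v_s)\to0$ as distributions. This function is twice the sum of the three principal $2\times2$ minors of $D^2v_s$, and these are nonnegative. So each minor tends to zero in $L^1_{\mathrm{loc}}(\R^3)$.

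By Fubini's theorem and the weak continuity of the Monge--Amp\`ere measure \cite[Chapter~2]{Figalli}, there is a $t$ such that $w:=v(\cdot,\cdot,t)$ has Monge--Amp\`ere measure zero. Thus the subgradients of $w$ form a null set. This set contains the interior of the convex set on which the Legendre transform of $w$ is finite. The latter set therefore lies in a line, and $w$ is affine in the direction $d$ orthogonal to that line. A convex function on $\R^3$ which is affine on one line is affine with the same slope on all parallel lines. Hence $D^2v\,d=0$.
\end{proof}

\begin{lemma}\label{lem:detect}
For all $\Lambda$ and $\varepsilon>0$ there are $K\geq1$ and $\delta>0$ such that the following holds. If $\W\leq\Lambda$ and $B_s(z)$ is $\varepsilon$-tilted, then
\[
 \omega(B_{Ks}(z))>\delta s\qquad\text{or}\qquad\int_{B_{Ks}(z)}|H|^2\dd\mu>\delta .
\]
\end{lemma}
\begin{proof}
Suppose not. After translating and scaling, there are surfaces $\Sigma_j$ with $\W\leq\Lambda$ for which $B_1=B_1(0)$ is $\varepsilon$-tilted, while $\omega(B_j)$ and $\int_{B_j}|H|^2\dd\mu$ are at most $1/j$. Choose $s_j\leq1/j$ with $\int_{B_{j-1}}\E_{s_j}\dd z\leq2/j$. Write $u^j,X^j,G^j,N^j,\mu^j,h^j$ for the objects belonging to $\Sigma_j$, mollified at scale $s_j$. Subtract an affine function so that $u^j$ and $X^j$ have mean zero on $B_1$. Note that $G^j\to0$ in $L^2_{\mathrm{loc}}$.

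The fields $X^j$ are bounded in $L^4(B_R)$ for every $R\geq1$. Indeed, the part of the area measure in $B_{3R}$ is handled by Lemma~\ref{lem:L4}. By \eqref{eq:upper}, the potential of the remaining part has Hessian at most $C\Lambda/R$ on $B_{2R}$. The normalization then controls the additive constant.

Moreover, $DX^j=N^j+G^j$ is bounded in $L^1_{\mathrm{loc}}$. By Rellich's theorem and the $L^4$ bound, a subsequence of $u^j$ converges in $W^{1,2}_{\mathrm{loc}}$ to a function $v$. We have $N^j\to D^2v$ as measures, so $v$ is convex.

Testing \eqref{eq:II} with a cutoff function shows that $|X^j|^2\mu^j$ is bounded in $L^1_{\mathrm{loc}}$. By \eqref{eq:CS}, it follows that $\langle X^j,h^j\rangle\to0$ in $L^1_{\mathrm{loc}}$. We may thus pass to the limit in \eqref{eq:I} and \eqref{eq:null}, and $v$ satisfies the hypothesis of Lemma~\ref{lem:convex}. Hence there is a unit vector $n$ with $\langle D^2v,I-n\otimes n\rangle=0$.

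Since $s_j\to0$, the measures $(\nu\otimes\nu)\mu$ of $\Sigma_j$ also converge to $D^2v$. Therefore $\int_{\Sigma_j\cap B_1}|\nu\times n|^2\dd\mu\to0$. As $|\nu(x)\times\nu(y)|\leq|\nu(x)\times n|+|\nu(y)\times n|$, the ball $B_1$ is not $\varepsilon$-tilted for large $j$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tilt}(ii)]
By the Vitali covering lemma, there are $\varepsilon$-tilted balls $B_{s_i}(z_i)$ with $s_i\leq r$ such that the $B_{Ks_i}(z_i)$ are disjoint and the $B_{5Ks_i}(z_i)$ cover the union in question. The radii $s_i$ for which the first alternative of Lemma~\ref{lem:detect} holds add up to at most $\omega(\R^3)/\delta$. The second alternative holds for at most $4\Lambda/\delta$ indices, and every $\varepsilon$-tilted ball has radius at most $\varepsilon^{-1/4}\sqrt\A$.
\end{proof}

\section{The tiling induced by a triangulation}\label{sec:tiling}
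From now on, $\Sigma\subset\R^3$ is closed, connected, and embedded. We cut it along a triangulation, as in Kneser's theory of normal surfaces \cite{Kneser}. We work at unit scale and rescale the surface later.

\subsection{Choice of the triangulation}
Start from the standard periodic triangulation of $\R^3$ with vertex set $\Z^3$ and six tetrahedra in each unit cube. Fix a small $\sigma>0$ such that moving each vertex by at most $\sigma$ gives a triangulation with uniformly nondegenerate tetrahedra. We use the same letter for a tetrahedron and for its perturbations.

For each tetrahedron $T$, let $B_T$ be the ball of radius $3$ about its unperturbed barycenter. These balls have bounded overlap, and $B_1(x)\subset B_T$ for all $x$ in any perturbation of $T$. Put $m_T:=\mu(B_T)\leq C\W$. We consider only the finitely many $T$ with $m_T>0$. Choose a unit vector $n_T$ which minimizes
\[
 \varepsilon_T:=\int_{B_T}t_T^2\dd\mu,\qquad\text{where } t_T:=|\nu\times n_T| .
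\]
Comparing $n_T$ with $\nu(y)$ and integrating over $y\in\Sigma\cap B_T$, we get from Theorem~\ref{thm:tilt}(i) that
\begin{equation}\label{eq:sumeps}
 \sum_Tm_T\varepsilon_T\leq C\,\W^{3/2}\sqrt\A .
\end{equation}

Now move the vertices independently and uniformly in balls of radius $\sigma$. Almost surely, all simplices are transverse to $\Sigma$. The points where $\Sigma$ meets an edge are called \emph{nodes}, and $\mathcal N_T$ denotes the set of nodes on $T$. For a Borel function $f\geq0$ on $\Sigma$ and a ball $B$ of radius $\rho$, we have
\begin{equation}\label{eq:expect}
 \mathbb E\Bigl[\sum_{v\in\mathcal N_T}f(v)+\int_{\Sigma\cap\partial T}f\dd s\Bigr]\leq C\int_{B_T}f\dd\mu,
 \qquad
 \mathbb P(\partial T\cap B\neq\emptyset)\leq C\rho .
\end{equation}
Indeed, the four vertices have bounded joint density. One may therefore fix their differences, integrate over the translations of $T$, and apply the area and coarea formulas.

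\begin{lemma}\label{lem:choice}
There are universal constants $\alpha,C>0$ with the following property. Suppose that for each $T$ we are given at most five nonnegative random variables $Y$, depending only on the vertices of $T$. Then the triangulation can be chosen transverse to $\Sigma$ and such that, for all $T$,
\begin{enumerate}[label=\textup{(\roman*)}]
\item $|\langle e,n_T\rangle|\geq\alpha$ for the unit direction $e$ of every edge of $T$;
\item $\#\mathcal N_T\leq Cm_T$;
\item $Y\leq C\,\mathbb E[Y]$ for each of the given variables.
\end{enumerate}
\end{lemma}
\begin{proof}
We use the Lov\'asz local lemma \cite[Chapter~5]{AS}: if each of finitely many events has probability at most $1/(4d)$ and is independent of the family of all but at most $d$ of the others, then with positive probability none of them occurs. The event that one of the conditions fails for $T$ depends only on the vertices of $T$, so we may take $d$ universal. Its probability is at most $1/(4d)$ if $\alpha$ is small and $C$ is large, by \eqref{eq:expect} and Markov's inequality.
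\end{proof}

Fix such a triangulation. An \emph{arc} is a component of the intersection of $\Sigma$ with a face which is not a closed curve. It joins two distinct nodes, and its \emph{chord} is the segment between them. The components of $\Sigma\cap\partial T$ are Jordan curves, and those containing a node are called \emph{circuits}.

We call $T$ \emph{coherent} if, for every arc in $\partial T$, the function $\langle\nu,n_T\rangle$ is nonzero and has the same sign at the two endpoints. In that case, let $\theta_T$ be the largest of the numbers
\[
 t_T(v),\quad v\in\mathcal N_T,\qquad\text{and}\qquad|\langle d,n_T\rangle|,\quad d\text{ the unit direction of a chord in }\partial T,
\]
with $\theta_T:=0$ if there are no nodes. If $T$ is not coherent, put $\theta_T:=1$.

\begin{lemma}\label{lem:normal}
Suppose that $T$ is coherent and that $t_T\leq\alpha/2$ on $\mathcal N_T$. Then each circuit in $\partial T$ meets each edge at most once. It meets the same edges, in the same cyclic order, as some section of $T$ by a plane orthogonal to $n_T$.
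\end{lemma}
\begin{proof}
Measure height in the direction $n_T$ and direct all edges upwards. At a node on an edge with direction $e$, the signs of $\langle\nu,e\rangle$ and $\langle\nu,n_T\rangle$ agree by Lemma~\ref{lem:choice}(i). By coherence, this sign is the same at all nodes of a circuit $\gamma$.

The Jordan curve $\gamma$ divides the sphere $\partial T$ into two disks, and the sign just considered determines which of them the edge enters. So the edges always cross $\gamma$ from one disk $U_-$ into the other disk $U_+$. In particular, no edge crosses twice. Each disk contains a vertex, and every vertex in $U_-$ is lower than every vertex in $U_+$. A horizontal plane separating these two sets of vertices meets the same edges as $\gamma$. On each face, both curves join the same two edges or are both absent, so the cyclic orders agree.
\end{proof}

\subsection{The genus which is not contained in the tiles}
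\begin{lemma}\label{lem:genus}
For every triangulation as in Lemma~\ref{lem:choice},
\[
 p-\dim V(C\W)\leq C\sum_Tm_T\theta_T^2 .
\]
\end{lemma}
The proof combines the counting of sign changes from Cauchy's rigidity theorem with an average over height functions, as in \cite{Banchoff}.
\begin{proof}
\emph{Step 1: Replacing the tiles by disks.} Let $R$ be a closed regular neighborhood in $\Sigma$ of the intersection of $\Sigma$ with the union of all faces. Let $S$ be the closure of $\Sigma\setminus R$. Attach a disk to each boundary circle of $R$. This gives a closed oriented surface $\Sigma'$, possibly disconnected. Let $p'$ be the sum of the genera of its components.

Let $I_R$ and $I_S$ be the images of $H_1(R)$ and $H_1(S)$ in $H_1(\Sigma)$. The exact sequence
\[
 H_1(S)\to H_1(\Sigma)\to H_1(\Sigma,S)\cong H^1(R)
\]
shows that $I_S$ is the annihilator of $I_R$ under the intersection form. Hence $\dim I_R+\dim I_S=2p$. The space $H_1(R)$ is spanned by the boundary circles, which lie in $S$, and by $2p'$ further classes. Thus $\dim I_R\leq\dim I_S+2p'$, and so $\dim I_S\geq p-p'$. Each component of $S$ lies in one tetrahedron, so $I_S\subset V(C\W)$ by Lemma~\ref{lem:area}(ii). It remains to bound $p'$.

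\emph{Step 2: Counting sign changes.} The components of $\Sigma'$ without nodes are spheres. On the others, the nodes, arcs, and circuits give the vertices, edges, and faces of a cell decomposition.

Let $w$ be a unit vector such that $\langle\cdot,w\rangle$ takes different values at different nodes. For a node $v$, list in cyclic order the unit directions $d_j$ of the chords leaving $v$. For a circuit $\gamma$, list the unit directions $d_j$ of its chords as it is traversed. Let $s(v)$ and $s(\gamma)$ be the numbers of sign changes in the corresponding cyclic sequences $\langle d_j,w\rangle$.

Each corner of the cell decomposition produces a sign change either for its node or for its circuit, but not for both. There are twice as many corners as arcs. So the Euler characteristic of a component equals
\[
 \sum_v\Bigl(1-\frac{s(v)}2\Bigr)+\sum_\gamma\Bigl(1-\frac{s(\gamma)}2\Bigr).
\]
The highest and the lowest node of each component have $s(v)=0$. Therefore
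\begin{equation}\label{eq:signs}
 2p'\leq\sum_v\Bigl(\frac{s(v)}2-1\Bigr)_++\sum_\gamma\Bigl(\frac{s(\gamma)}2-1\Bigr)_+ .
\end{equation}

\emph{Step 3: Almost flat nodes and circuits.} For a node $v$, put $n:=\nu(v)$ and $\theta:=\max_{T\ni v}\theta_T$. For a circuit in $\partial T$, put $n:=n_T$ and $\theta:=\theta_T$. We claim that in both cases
\begin{equation}\label{eq:two}
 s\leq2\qquad\text{whenever }|w\times n|>C\theta .
\end{equation}
By enlarging $C$, we may assume that $\theta$ is smaller than a fixed universal constant. Then the tetrahedra involved are coherent, and the edges involved have directions $e$ with $|\langle e,n\rangle|\geq\alpha/2$.

Projection along such an $e$ maps $e^\perp$ onto $n^\perp$ with bounded distortion. Hence, for each face $F$ containing the edge, there is a unique unit vector $d_F\perp n$ pointing from the edge into $F$. As $F$ goes around the edge, $d_F$ goes once around the unit circle of $n^\perp$, and consecutive angles lie in $[c,\pi-c]$. The direction of a chord in $F$ which starts on this edge has the form $d=ae+bd_F$ with $b\geq0$. Since $|\langle d,n\rangle|\leq C\theta$, we get $|a|\leq C\theta$, and so $|d-d_F|\leq C\theta$.

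It follows that $|d_j-d_j^0|\leq C\theta$, where the unit vectors $d_j^0\in n^\perp$ go once around the circle with gaps at least $c$. For a node, this was just shown. For a circuit, Lemma~\ref{lem:normal} shows that the $d_j^0$ are the directions of the sides of a convex polygon, whose angles lie in $[c,\pi-c]$ by the preceding paragraph.

If $|w\times n|>C\theta$ with $C$ large, then $\langle d_j,w\rangle$ and $\langle d_j^0,w\rangle$ have the same sign, except possibly for one index near each of the two zeros of $\langle\cdot,w\rangle$ on that circle. This proves \eqref{eq:two}.

\emph{Step 4: Averaging.} The unit vectors $w$ with $|w\times n|\leq C\theta$ form a set of measure at most $C\theta^2$. Moreover, $s(v)\leq C$, and $s(\gamma)$ is at most the number of nodes on $\gamma$. Averaging \eqref{eq:signs} over $w$ and using Lemma~\ref{lem:choice}(ii), we conclude that
\[
 p'\leq C\sum_T\#\mathcal N_T\,\theta_T^2\leq C\sum_Tm_T\theta_T^2 .\qedhere
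\]
\end{proof}

\section{Proof of the main results}
It remains to estimate $\theta_T$. For Theorem~\ref{thm:systole}, it is enough to integrate the second fundamental form along the arcs.

\begin{proof}[Proof of Theorem~\ref{thm:systole}]
If $p\leq\W$, the claim follows from Lemma~\ref{lem:area}(iii). So assume $p>\W$. Put $\kappa_T:=\int_{B_T}|A|^2\dd\mu$, so that $\sum_T\kappa_T\leq Cp$ by \eqref{eq:GB}. By Lemma~\ref{lem:choice} and \eqref{eq:expect}, we can choose the triangulation such that
\[
 Y_T:=\sum_{v\in\mathcal N_T}t_T(v)^2+\int_{\Sigma\cap\partial T}t_T|A|\dd s\leq C\bigl(\varepsilon_T+\sqrt{\varepsilon_T\kappa_T}\bigr).
\]

We claim that $\theta_T^2\leq CY_T$. As $\theta_T\leq1$, we may assume that $Y_T$ is small. Since $|\nabla t_T^2|\leq2t_T|A|$, we have $t_T^2\leq2Y_T$ on all arcs in $\partial T$. Hence $T$ is coherent. The unit tangent $\tau$ of an arc satisfies $|\langle\tau,n_T\rangle|\leq t_T$. By Lemma~\ref{lem:choice}(i), it is within $C\sqrt{Y_T}$ of one of the two unit vectors orthogonal to $n_T$ in the plane of the face. By continuity, it is the same one along the whole arc. The direction of the chord is then also within $C\sqrt{Y_T}$ of this vector, and the claim follows.

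Put $E:=\W^{3/2}\sqrt\A$. Lemma~\ref{lem:genus}, \eqref{eq:sumeps}, and the bound $m_T\leq C\W$ give
\[
 p-\dim V(C\W)\leq CE+C\sqrt E\Bigl(\sum_Tm_T\kappa_T\Bigr)^{1/2}\leq CE+C\sqrt{E\W p}.
\]
Applying this to $r^{-1}\Sigma$, we find that for all $r>0$
\[
 p-\dim V(C\W r)\leq C\,\frac Er+C\Bigl(\frac{E\W p}{r}\Bigr)^{1/2}.
\]
For $r=C_1\W E/p$ with a large universal $C_1$, the right hand side is at most $p/2$. Thus $\ell_{\lceil p/2\rceil}\leq C\W^2E/p$.
\end{proof}

For Theorem~\ref{thm:count} we must avoid \eqref{eq:GB}, which depends on the genus. We obtain coherence instead by following the approximate tangent plane through all scales.

\begin{proof}[Proof of Theorem~\ref{thm:count}]
In this proof, constants may depend on $\Lambda$.

\emph{Step 1: A line field outside an exceptional set.} Let $\varepsilon>0$ be a small constant, fixed below. Let $Z$ be the union of all balls $B$ of radius at most $1$ which are $\varepsilon$-tilted or satisfy $\int_B|H|^2\dd\mu\geq c_0/2$. We apply Theorem~\ref{thm:tilt}(ii) to the former and the Vitali covering lemma to the latter. This covers $Z$ by balls of radii $\rho_i\leq C$ with $\sum_i\rho_i\leq C(1+\sqrt\A)$. Let $z_T$ be the sum of the radii of those balls which meet $B_T$. Then
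\begin{equation}\label{eq:sumz}
 \sum_Tz_T\leq C(1+\sqrt\A),\qquad\mathbb P(\partial T\cap Z\neq\emptyset)\leq Cz_T .
\end{equation}

For $x\in\Sigma\setminus Z$ and $0<s\leq1$, Lemma~\ref{lem:area}(i) gives $\mu(B_{s/2}(x))\geq cs^2$. In the notation of Section~\ref{sec:potential}, this implies $\mu_s(x)\geq c/s$. The matrix
\[
 M(x,s):=N_s(x)/\mu_s(x)
\]
is positive semidefinite with trace one. By \eqref{eq:qN}, $1-|M|^2=q(M)\leq C\varepsilon$ with a universal $C$. Fix $\varepsilon$ so that this is less than $1/2$. Then the largest eigenvalue of $M$ exceeds $1/2$, and its eigenspace $\xi(x,s)$ is a line depending continuously on $(x,s)$. Since $\Sigma$ is smooth and embedded, $\xi$ extends continuously to $s=0$ by $\xi(x,0)=\R\nu(x)$.

If $\xi(x,s)\perp n_T$, then $\langle Mn_T,n_T\rangle<1/2$. Hence
\begin{equation}\label{eq:notperp}
 \frac1{\mu_s(x)}\int\psi_s(x-y)\,t_T(y)^2\dd\mu(y)<\frac12\qquad\Longrightarrow\qquad\xi(x,s)\not\perp n_T .
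\end{equation}

\emph{Step 2: Choice of the triangulation.} Let $P_T$ be the set of $x\in\Sigma$ with
\[
 \sup_{0<s\leq1}\frac1{\mu(B_s(x))}\int_{B_s(x)\cap B_T}t_T^2\dd\mu\geq\frac12 .
\]
The Besicovitch covering theorem gives $\mu(P_T)\leq C\varepsilon_T$.

For $0<\beta<1$, Lemma~\ref{lem:area}(i) and \eqref{eq:upper} show that there are at most $C\beta^{-2}$ disjoint balls of radius $\beta$ centered in $\Sigma\cap B_T$. So the probability that a vertex of $T$ lies within distance $\beta$ of $\Sigma$ is at most $C\beta$. We fix $\beta$ so small that Lemma~\ref{lem:choice}(iii), applied to the indicator function of this event, excludes it.

Using also \eqref{eq:expect} and \eqref{eq:sumz}, we obtain from Lemma~\ref{lem:choice} a triangulation whose vertices have distance at least $\beta$ from $\Sigma$ and which satisfies, for all $T$,
\begin{gather}
 \#(\mathcal N_T\cap P_T)+\sum_{v\in\mathcal N_T}t_T(v)^2+\int_{\Sigma\cap\partial T}t_T^2\dd s\leq C\varepsilon_T,\label{eq:good1}\\
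 \operatorname{length}(\Sigma\cap\partial T)\leq C,\qquad\quad \mathbf 1_{\{\partial T\cap Z\neq\emptyset\}}\leq Cz_T .\label{eq:good2}
\end{gather}

\emph{Step 3: The estimate for $\theta_T$.} We claim that
\begin{equation}\label{eq:theta}
 \theta_T^2\leq C(\varepsilon_T+z_T).
\end{equation}
We may assume that $\varepsilon_T+z_T$ is small. Then $\partial T$ misses $Z$, no node of $T$ lies in $P_T$, and $t_T\leq C\sqrt{\varepsilon_T}\leq\alpha/2$ at the nodes.

Let $\gamma\subset\partial T$ be an arc with endpoints $v_0,v_1$. On the rectangle $\gamma\times[0,1]$, lift $\xi$ to a continuous unit vector field $\hat\xi$ with $\hat\xi(\cdot,0)=\nu$. For $s=1$, the average in \eqref{eq:notperp} is at most $C\varepsilon_T<1/2$ on all of $\gamma$. For $x=v_0$ and $x=v_1$, it is less than $1/2$ for every $s$, because $x\notin P_T$ and $\psi$ is radially nonincreasing. So $\langle\hat\xi,n_T\rangle$ does not vanish on the three sides of the rectangle which lead from $(v_0,0)$ to $(v_1,0)$ through $\gamma\times\{1\}$. Thus $\langle\nu,n_T\rangle$ has the same sign at $v_0$ and $v_1$, and $T$ is coherent.

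By Lemma~\ref{lem:normal}, the points $v_0$ and $v_1$ lie on different edges of a face. They have distance at least $\beta$ from the common vertex, so $|v_1-v_0|\geq c$. On the other hand, \eqref{eq:good1} and \eqref{eq:good2} give
\[
 |\langle v_1-v_0,n_T\rangle|\leq\int_\gamma t_T\dd s\leq C\sqrt{\varepsilon_T}.
\]
This proves \eqref{eq:theta}.

\emph{Step 4: Conclusion.} Lemma~\ref{lem:genus}, \eqref{eq:theta}, \eqref{eq:sumeps}, and \eqref{eq:sumz} yield $p-\dim V(C)\leq C(1+\sqrt\A)$. After scaling,
\[
 p-\dim V(L)\leq C\bigl(1+\sqrt\A/L\bigr)\qquad\text{for all }L>0 .
\]
By Lemma~\ref{lem:area}(iii) we only need to consider $L\leq C\sqrt\A$, where the constant term can be absorbed. Lemma~\ref{lem:basis} provides the geodesics. The bound for $\ell_{p+1-k}$ follows by choosing $L$ with $C\sqrt\A/L=k/2$, and the last claim follows by summation.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:minimal}]
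By the monotonicity formula, the $t$-neighborhood of $\Sigma$ in $\mathbb S^3$ has volume at most $C\Lambda t$ for $t<1$. So some point of $\mathbb S^3$ has distance at least $c(\Lambda)$ from $\Sigma$. Stereographic projection from this point changes lengths on $\Sigma$ by a factor of at most $C(\Lambda)$. By conformal invariance, the Willmore energy of the image is the area of $\Sigma$. Theorem~\ref{thm:count} now gives the bounds for $V(L)$ and $\ell_1$.

A geodesic of $\Sigma$ has curvature at most $1+\max|A|$ as a curve in $\R^4$. Fenchel's theorem thus gives $2\pi\leq(1+\max|A|)\,\ell_1$.
\end{proof}

\section{Construction of the examples}\label{sec:examples}
The first construction is the usual desingularization by Scherk towers, see for instance \cite{Kapouleas}. The second is the doubling of a sphere by catenoids, as in \cite{KP}. No equation has to be solved in either case.

\begin{proof}[Proof of the claims in Example~\ref{ex:rate}]
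Consider a connected union of embedded closed surfaces of revolution with a common axis. Assume that their profile curves meet only in finitely many orthogonal double points, at distances $R\in[1,10]$ from the axis.

Near such a point, choose coordinates $(x_1,x_2)$ in the half-plane which are orthonormal at that point and in which the two curves are the axes. Let $x_3$ be $R$ times the angle of rotation, and put $\rho:=|(x_1,x_2)|$. In these coordinates, the Euclidean metric has coefficients $\delta_{ij}+O(\rho)$ with bounded derivatives.

Scherk's minimal surface $\{\sinh x_1\sinh x_2=\sin x_3\}$ approaches the planes $\{x_1=0\}$ and $\{x_2=0\}$ exponentially. Scale it by $R/k$, where $k$ is a large integer, and use it to replace the two crossing sheets, with a cutoff at a fixed small value of $\rho$. Doing so at each crossing gives a connected embedded surface $\Sigma_k$. Each crossing lowers the Euler characteristic by $2k$.

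In the modified regions we have
\[
 |A|\leq Cke^{-ck\rho}+O(1),\qquad |H|=O(1+\rho|A|)=O(1)\qquad\text{as }k\to\infty .
\]
Away from the crossing circles the convergence is smooth, and the area in $\{\rho<t\}$ is $O(t)$. Hence the area and the Willmore energy of $\Sigma_k$ converge to the sums of those of the original surfaces. For large $k$ we have $|A|\leq Ck$, so Fenchel's theorem gives $\ell(\Sigma_k)\geq c/k$.

Two orthogonal round spheres give $p=k-1$ and $\W\to8\pi$, which proves the first claim. For the second, take as profile curves $m$ nested tall rounded rectangles and $m$ nested wide ones, of unit size and bounded curvature, with $4m^2$ orthogonal crossings. Then $p=4m^2k+1$, while $\A$ and $\W$ are comparable to $m$ for large $k$. Thus $p\,\ell\geq cm^2\geq c\,\W^{3/2}\sqrt\A$.
\end{proof}

For the other two examples, choose $p+2$ points on the unit sphere with mutual distances at least $c/\sqrt p$. By a cutoff in graph coordinates, as in \cite[Lemma~6.1]{MRS}, flatten the sphere near each point, so that it contains planar disks of radius $3\rho$ centered there. For $\rho$ small enough, depending on $p$, the resulting surface $S$ is $C^1$-close to the sphere and has $\W(S)<4\pi+1/2$. After decreasing $c$, every closed curve on $S$ of length at most $c/\sqrt p$ lies in a topological disk which contains at most one of the planar disks and misses the others.

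\begin{proof}[Proof of the claim in Example~\ref{ex:number}]
For small $a>0$, take the two parallel surfaces of $S$ at distance $\delta:=a\log(2\rho/a)$. Over $p+1$ of the planar disks, join them by the catenoid with height $\pm a\operatorname{arcosh}(|y|/a)$. On $\{\rho\leq|y|\leq2\rho\}$ this differs from $\pm\delta$ by $O(a)$ in $C^2$, and we interpolate there. We obtain embedded surfaces of genus $p$ with $\W\to2\W(S)<9\pi$ and $\A\to2\A(S)$ as $a\to0$.

A closed curve of length at most $c/\sqrt p$ lies over a disk in $S$ which contains at most one neck. Its class thus belongs to the span of the $p+1$ waists, which has dimension $p$. Hence $\ell_{p+1}\geq c/\sqrt p$.
\end{proof}

\begin{proof}[Proof of the claims in Example~\ref{ex:immersed}]
Take a threefold cyclic cover of $S$ which is totally branched over the $p+2$ points. It exists because there are $p+2$ nonzero residues modulo $3$ with sum zero. By the Riemann--Hurwitz formula, its genus is $p$.

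Enneper's surface is an immersed minimal plane whose end is a three-valued graph with $j$-th derivatives of order $|y|^{2/3-j}$. After scaling by $a$, this graph is $O(a^{1/3})$ in $C^2$ over $\{\rho\leq|y|\leq2\rho\}$. Use it to replace each branched disk, interpolating over that annulus. This gives smooth immersions with $\W\to3\W(S)<13\pi$ and $\A\to3\A(S)$ as $a\to0$.

A closed curve of length at most $c/\sqrt p$ lies over a disk in $S$ with at most one branch point. The preimage of this disk is a disjoint union of disks, so the curve is contractible. Hence $\ell_1\geq c/\sqrt p$. A generic $C^2$-small perturbation in $\R^5$ is an embedding with the same properties.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AS} N.~Alon and J.~H.~Spencer, \emph{The probabilistic method}, 4th ed., Wiley, 2016.
\bibitem{AP} J.~C.~\'Alvarez Paiva, \emph{Total mean curvature and closed geodesics}, Bull. Belg. Math. Soc. Simon Stevin \textbf{4} (1997), 373--377.
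\bibitem{BPS} F.~Balacheff, H.~Parlier, and S.~Sabourau, \emph{Short loop decompositions of surfaces and the geometry of Jacobians}, Geom. Funct. Anal. \textbf{22} (2012), 37--73.
\bibitem{Banchoff} T.~Banchoff, \emph{Critical points and curvature for embedded polyhedra}, J. Differential Geom. \textbf{1} (1967), 245--256.
\bibitem{BK} M.~Bauer and E.~Kuwert, \emph{Existence of minimizing Willmore surfaces of prescribed genus}, Int. Math. Res. Not. (2003), no.~10, 553--576.
\bibitem{BS} P.~Buser and P.~Sarnak, \emph{On the period matrix of a Riemann surface of large genus}, Invent. Math. \textbf{117} (1994), 27--56.
\bibitem{CW} H.~I.~Choi and A.~N.~Wang, \emph{A first eigenvalue estimate for minimal hypersurfaces}, J. Differential Geom. \textbf{18} (1983), 559--562.
\bibitem{DH} J.~Dibble and J.~A.~Hoisington, \emph{Mean curvature and closed geodesics in convex hypersurfaces}, arXiv:2606.04112.
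\bibitem{Figalli} A.~Figalli, \emph{The Monge--Amp\`ere equation and its applications}, European Mathematical Society, 2017.
\bibitem{Gromov83} M.~Gromov, \emph{Filling Riemannian manifolds}, J. Differential Geom. \textbf{18} (1983), 1--147.
\bibitem{Gromov96} M.~Gromov, \emph{Systoles and intersystolic inequalities}, Actes de la Table Ronde de G\'eom\'etrie Diff\'erentielle (Luminy, 1992), Soc. Math. France, 1996, 291--362.
\bibitem{Kapouleas} N.~Kapouleas, \emph{Complete embedded minimal surfaces of finite total curvature}, J. Differential Geom. \textbf{47} (1997), 95--169.
\bibitem{Kneser} H.~Kneser, \emph{Geschlossene Fl\"achen in dreidimensionalen Mannigfaltigkeiten}, Jahresber. Deutsch. Math.-Verein. \textbf{38} (1929), 248--260.
\bibitem{KP} W.~K\"uhnel and U.~Pinkall, \emph{On total mean curvatures}, Quart. J. Math. Oxford \textbf{37} (1986), 437--447.
\bibitem{Kusner} R.~Kusner, \emph{Comparison surfaces for the Willmore problem}, Pacific J. Math. \textbf{138} (1989), 317--345.
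\bibitem{Lawson} H.~B.~Lawson, \emph{Complete minimal surfaces in $S^3$}, Ann. of Math. (2) \textbf{92} (1970), 335--374.
\bibitem{MS} H.~Matthiesen and A.~Siffert, \emph{The systole of large genus minimal surfaces in positive Ricci curvature}, Geom. Topol. \textbf{25} (2021), 1819--1849.
\bibitem{MichaelSimon} J.~H.~Michael and L.~M.~Simon, \emph{Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$}, Comm. Pure Appl. Math. \textbf{26} (1973), 361--379.
\bibitem{MRS} M.~M\"uller, F.~Rupp, and C.~Scharrer, \emph{Short closed geodesics and the Willmore energy}, arXiv:2304.01809.
\bibitem{NV} A.~Naber and D.~Valtorta, \emph{The singular structure and regularity of stationary varifolds}, J. Eur. Math. Soc. \textbf{22} (2020), 3305--3382.
\bibitem{Reilly} R.~C.~Reilly, \emph{Applications of the Hessian operator in a Riemannian manifold}, Indiana Univ. Math. J. \textbf{26} (1977), 459--472.
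\bibitem{Serre} D.~Serre, \emph{Divergence-free positive symmetric tensors and fluid dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{35} (2018), 1209--1234.
\bibitem{Simon} L.~Simon, \emph{Existence of surfaces minimizing the Willmore functional}, Comm. Anal. Geom. \textbf{1} (1993), 281--326.
\bibitem{Song} A.~Song, \emph{Morse index, Betti numbers, and singular set of bounded area minimal hypersurfaces}, Duke Math. J. \textbf{172} (2023).
\bibitem{Topping} P.~Topping, \emph{Relating diameter and mean curvature for submanifolds of Euclidean space}, Comment. Math. Helv. \textbf{83} (2008), 539--546.
\end{thebibliography}
\end{document}
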